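# Non-uniqueness for every smooth vortex sheet of one sign in 2d incompressible Euler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the 2d incompressible Euler equations with initial vorticity a smooth positive density on a smooth closed curve. Delort's theorem provides a weak solution whose vorticity remains a nonnegative measure. We show that every such sheet has a continuum of solutions of this kind, any two of which separate immediately. The sheet breaks into a row of vortices that merge in pairs through infinitely many scales. Each vortex is a Cantor-like cluster steered by its own substructure.

## 1 Introduction

### 1.1 Motivation

We study the equations
$$u_t+\nabla\cdot(u\otimes u)+\nabla p=0,\qquad \nabla\cdot u=0$$
in the plane, when the vorticity $\omega=\nabla\times u$ is initially a measure on a curve. While such a *vortex sheet* stays regular, it follows the Birkhoff–Rott equation. That equation is locally solvable for analytic data [22], but the Kelvin–Helmholtz instability makes it ill-posed for merely smooth data [3].

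The general existence theorem is due to Delort [7]. If $\omega(0)$ is a nonnegative compactly supported measure in $H^{-1}$, there is a global weak solution $u\in L^\infty_{\rm loc}(L^2_{\rm loc})$ whose vorticity stays a nonnegative measure. We call the set of such solutions *Delort's class*.

Whether a sheet determines its solution in this class is a long-standing question [6, 9]. Computations of Pullin [18] and of Lopes Filho, Lowengrub, Nussenzveig Lopes and Zheng [16] suggest that it need not. This was the main motivation for Elling's construction of self-similar algebraic spirals [8], which was later extended considerably [20].

The known non-uniqueness theorems for the unforced equations are of two kinds.

- Convex integration gives many solutions for flat and curved sheets [23, 17], with no bound on the vorticity as a measure. Variants that keep such a bound [2, 15] are built from dipoles, which carry both signs.
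- Cascades of instabilities from small to large scales give non-uniqueness with vorticity in $L^p$ [4, 11], even with nonnegative vorticity [5]. The data are designed for the purpose and contain infinitely many unstable structures.

Here we start from an arbitrary smooth sheet and keep the sign of the vorticity.

### 1.2 Main result

Let $z_0:\mathbb R/\mathbb Z\to\mathbb C$ be a smooth embedding, let $\Gamma>0$, and put $\omega_0=\Gamma\,(z_0)_\#ds$. Every smooth closed sheet with positive density has this form. Velocities are always given by the Biot–Savart law, and weak solutions are tested against divergence-free fields in $C_c^\infty$.

**Theorem.** *There are $T_*,\alpha,C>0$ and a continuum of weak solutions $u\in C([0,T_*];L^2_{\rm loc})$ with initial vorticity $\omega_0$ and the following properties.*

1. *For every $t$, $\omega(t)$ is a nonnegative measure of mass $\Gamma$, supported within distance $Ct$ of the initial curve. It gives mass at most $Cr^\alpha$ to each disc of radius $r$.*
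2. *Any two of the solutions differ at arbitrarily small positive times.*

*Each of them extends to a global solution in Delort's class.*

**Remark.** No force acts, and no symmetry, smallness or analyticity is assumed. For an analytic sheet, even the classical Birkhoff–Rott solution is not unique in Delort's class.

**Remark.** The local kinetic energy is continuous in time. We do not prove the energy inequality for these solutions, and do not expect it to hold. The theorem therefore does not decide uniqueness under that condition, or among inviscid limits. Our solutions are also not Pullin's spirals.

### 1.3 Overview

A small cluster of vortices moves like a point vortex, up to corrections involving its second and third moments. A cluster that can choose the time averages of these moments can slowly steer itself and its neighbours. We call it an *actuator*.

The basic example is a *motor*: three vortices in 3:1 resonance, whose quadrupole moment has a nonzero mean. The phase of this mean obeys a pendulum equation, and a very weak control is enough to drive it. That control can be supplied by the three vortices themselves, if they are smaller actuators. External forcing is then needed only at the bottom of the hierarchy, and it disappears as the depth tends to infinity (Section 3).

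In Section 4 we assemble larger motors from smaller ones. In Section 5 we linearize about a periodic row and stabilize its Kelvin–Helmholtz modes at all relevant wavelengths. In Section 6 neighbours in the row merge in pairs. A merger at spacing $L$ takes time $O(L)$, so infinitely many generations fit into a finite time. Section 7 passes to the limit.

Moving a force to ever smaller scales is an idea of Shnirelman [21]. Driving slow variables by a choice of fast states goes back to Gelfreich and Turaev [10]. Passing information upward through remote strain is the mechanism of [4, 5, 11]. Hierarchical vortex configurations are studied in [12], and pairing in mixing layers was observed in [24].

## 2 Preliminaries

### 2.1 Notation

We identify $\mathbb R^2$ with $\mathbb C$, put $K(z)=1/z$, and call circulation divided by $2\pi$ *mass*. A choice of units for length and mass fixes the unit of time as length²/mass. We write $\langle\cdot\rangle$ for a time mean and $\Delta$ for the change over a time window.

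### 2.2 Clusters

A *cluster* is a finite set of point vortices $z_p$ with masses $m_p>0$, total mass $m$ and center of mass $\zeta$. Its moments and its *size* are
$$I=\sum m_p|z_p-\zeta|^2,\quad Q=\sum m_p(z_p-\zeta)^2,\quad M=\sum m_p(z_p-\zeta)^3,\quad r=\sqrt{I/m}.$$
It moves by
$$\dot{\bar z}_p=-i\sum_{p'\ne p}m_{p'}K(z_p-z_{p'})-if(t,z_p)+g_p .$$
The *ambient field* $f$ is holomorphic near the cluster and comes from all other vortices.

Our clusters consist of *seeds*, which are pairs of equal vortices. The forcing $g_p$ turns a seed about its own center, at speed at most $C$ times its mass divided by its size. It contributes nothing to $\dot\zeta$ or $\dot I$.

Suppose the cluster lies within $O(r)$ of $\zeta$ and $f'''=O(1)$. The internal interactions cancel in $\dot I$, so
$$\dot I=2\operatorname{Im}\sum m_p(z_p-\zeta)f(z_p)=\operatorname{Im}\big(2f'(\zeta)Q+f''(\zeta)M\big)+O(mr^4).\tag{1}$$
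In particular $|\dot I|\le 2I\sup|f'|$.

For separated clusters, Taylor expansion gives $m_j\dot{\bar\zeta}_j=\sum_lF_{jl}$, where $F_{jl}=-F_{lj}$ and
$$F_{jl}=-i\Big[m_jm_lK+\frac{m_lQ_j+m_jQ_l}{2}K''+\frac{m_lM_j-m_jM_l}{6}K'''\Big](\zeta_j-\zeta_l)+O\Big(\frac{m_jm_lr^4}{|\zeta_j-\zeta_l|^5}\Big).\tag{2}$$

For $\varphi\in C^2$, the internal interactions and the forcing contribute
$$\sum_{p\ne p'}m_pm_{p'}W_\varphi(z_p,z_{p'})+O\Big(\|\nabla^2\varphi\|_\infty\sum_{\rm seeds}m^2\Big)\tag{3}$$
to $\frac d{dt}\sum m_p\varphi(z_p)$. Here
$$W_\varphi(z,z')=\frac{(\nabla\varphi(z)-\nabla\varphi(z'))\cdot(z-z')^\perp}{2|z-z'|^2}$$
is bounded. Hence the field of a cluster, seen from a distance, is Lipschitz in time however fast the internal motion is.

### 2.3 Two and three vortices

For points $\zeta_j$ with masses $m_j$, measured from their center of mass, let
$$H=-\sum_{j<l}m_jm_l\log|\zeta_j-\zeta_l|,\qquad \mathcal I=\sum m_j|\zeta_j|^2,\qquad \mathcal Q=\sum m_j\zeta_j^2,$$
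$$S_j=\sum_{l\ne j}m_lK'(\zeta_j-\zeta_l),\qquad h=H+\tfrac12\Big(\sum_{j<l}m_jm_l\Big)\log\mathcal I .$$
The free motion conserves $H$ and $\mathcal I$, and $h$ is scale invariant.

We use the classical picture for three positive masses [1]. Modulo similarities, the configurations (*shapes*) form a sphere without three collision points, at which $h\to+\infty$. The shape moves along level curves of $h$. The collinear shapes form a circle $\mathcal C$ through the collision points. Reflection fixes $\mathcal C$ and reverses the motion. The equilibria are the two equilateral shapes, which are strict minima of $h$, and one nondegenerate saddle on each of the three arcs of $\mathcal C$.

## 3 Actuators

### 3.1 Definitions

Let $q=Q/I$ and $q'=M/(Ir)$. The *own units* of a cluster are those with $m=r=1$.

An *actuator* with constants $R,T,\eta,\kappa$ consists of a cluster, a similarity-invariant set of *ready* configurations, and a rule that chooses the forcing from the past motion. It must have the following property.

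Start from a ready configuration, in own units. Let a duration $\tau\in[T,2T]$ and a *command* $\chi\in\mathbb C$ with $|\chi|\le\kappa$ be given. Assume that, for $|z|\le2R$,
$$|f'(t,\zeta(t)+z)|\le\eta,\qquad t\mapsto f'(t,\zeta(t)+z)\text{ is 1-Lipschitz}.\tag{4}$$
Then the cluster stays within $R$ of its center as long as (4) holds. If (4) holds on $[0,\tau]$, the cluster is ready at time $\tau$ and $|\langle q\rangle-\chi|\le\kappa/10$.

We call $[0,\tau]$ a *round*. We always take $\eta T$ small, so that the size changes little in a round.

A *motor* is an actuator with $T=T_0/\rho$ and $\eta=\rho^{5/2}$ that can do more. Given $s$ with $0<|s|\le\Lambda\rho^2$, the bound in (4) may be replaced by $|f'-s|\le\eta$. The command may then be any number within $\kappa$ of the segment $[-a,a]\,\bar s/|s|$. The constants $R,a,\Lambda,\kappa,T_0$ will be fixed first, and the small number $\rho$ afterwards.

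A seed is a motor if $a+\kappa\le1$, $R\ge2$ and $T$ is large. Indeed, its $q$ is a unit number whose argument we prescribe.

### 3.2 Tracking and resizing

**Lemma 1.** *Let an actuator of mass comparable to 1 lie in an ambient field for which $f'$ is bounded and Lipschitz in time on a fixed disc about $\zeta$. Suppose its size $r$ is small enough, and let $\delta=Tr^2/m$. On any window of length bounded below we can achieve either of the following, with the actuator ready at the end.*

*(a) $\big|\int_0^t(q-\chi)\big|\le C\delta$ for all $t$, where $\chi(t)$ is a given Lipschitz function with $|\chi|\le\kappa/2$.*

*(b) If $|f'(\zeta)|\ge c_0$, then $\log I$ approaches and then follows, within $C\delta$, a given path of slope at most $c_0\kappa$.*

*For a motor and small $\rho$ it suffices that $r\le2\rho$ and $4|f'|\le\Lambda m$, and the constants are independent of $\rho$. If also $|f'(\zeta)|\ge c_0$, then in (a) $\chi$ may be within $\kappa/2$ of the segment $[-a,a]\overline{f'(\zeta)}/|f'(\zeta)|$.*

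*Proof.* In own units $f'=O(r^2)$, so (4) holds for small $r$. For a motor, take for $s$ the value of $f'(\zeta)$ at the start of the round. Then $|s|\le\Lambda\rho^2$, and
$$|f'-s|\le C(r+\delta)r^2=O(\rho^3)\le\eta .$$
Since the durations are flexible, the window can be tiled exactly by rounds. Consecutive durations $\tau_n$ have ratio at most 3.

For (a), let $E_n$ be the accumulated error at the start $t_n$ of round $n$. Give the command $\chi(t_n)-E_n/\tau_n$. If $|E_n|\le\kappa\tau_{n-1}/8$, this command is allowed, and
$$|E_{n+1}|\le\kappa\tau_n/10+O(\tau_n^2)\le\kappa\tau_n/8 .$$

For (b), give the command $\pm i\kappa\overline{f'(\zeta)}/|f'(\zeta)|$. By (1), $\log I$ then changes by at least $\frac32c_0\kappa\tau_n$, in the direction we choose. ∎

### 3.3 Windows

Consider two or three ready actuators of fixed masses, with sizes satisfying $|\log(r_j/\sigma)|\le\sigma^{1/2}$. Let the external field $F$ have $F'$ Lipschitz in time and $|F'-s|\le\sigma^{5/2}$, where $s$ is constant and $|s|\le\Lambda\sigma^2$.

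Let $\zeta^0(t)$ be the free motion from the same centers, on a window of length bounded above and below. Assume it stays in a compact collision-free set, and that $\int|S_j|^2\ge c>0$ along it.

**Lemma 2.** *Let $\chi_j(t)$ be commands as in Lemma 1(a), with $\kappa/4$ in place of $\kappa/2$, such that $\int\operatorname{Im}(S_j\chi_j)=0$. For small $\sigma$ we can arrange that $\zeta=\zeta^0+O(\sigma^2)$, that the actuators end ready with $|\log(r_j/\sigma)|\le C\sigma$, and that for Lipschitz $g$*
$$\int gQ_j=m_j\sigma^2\int g\,\chi_j\exp\Big(2\int_0^t\operatorname{Im}(S_j\chi_j)\Big)+O(\sigma^{5/2}).\tag{5}$$
*For $\chi_j=\lambda_j\bar S_j\frac d{dt}|S_j|^2$ with real $\lambda_j$ we obtain, up to errors $O(\sigma^{5/2})$,*
$$\Delta H=\frac{\sigma^2}4\sum m_j\lambda_j\int\Big(\frac d{dt}|S_j|^2\Big)^2+\frac12\operatorname{Re}(s\,\Delta\mathcal Q),\qquad \Delta\mathcal I=2\int\operatorname{Im}(s\mathcal Q).\tag{6}$$
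*The right sides are evaluated on $\zeta^0$. For motors we may take $\sigma=\rho$, with constants independent of $\rho$.*

*Proof.* Add to $\chi_j$ the multiple of $i\bar S_j$, of size $O(\sigma^{1/2})$, that cancels the initial size error according to (1). By (2), $\zeta-\zeta^0=O(\sigma^2)$. So the ambient field of actuator $j$ has $f'=S_j+O(\sigma)$. In all cases $\delta=O(\sigma)$. Lemma 1(a), equation (1) and an integration by parts now give the statement on sizes and (5).

By (2), the centers follow the Hamiltonian $H-\frac12\operatorname{Re}(s\mathcal Q+\sum Q_jS_j)$ up to $O(\sigma^{5/2})$. Hence
$$\dot H=\tfrac12\operatorname{Re}\Big(s\dot{\mathcal Q}+\sum Q_j\dot S_j\Big)+O(\sigma^{5/2}),$$
which gives the first formula in (6). The second is (1) for the whole cluster. ∎

We may also *park* one actuator at a size below $\sigma^2$ by Lemma 1(b). Its moments then enter only the error terms.

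### 3.4 Binaries

**Lemma 3.** *(a) Any two actuators form an actuator, their **binary**. It is ready when both are ready and have size $\epsilon r$, within the tolerance of Lemma 2. The ratio $\epsilon$ may be chosen arbitrarily small. A binary obeys a second, independent command for $\langle q'\rangle$, with the same bound and accuracy.*

*(b) Take a motor with mass fraction $m_1$, and park any actuator next to it at distance $|w|$. Keep the motor at size $\rho|w|$, and assume $\Lambda m_1\ge8$. For small $\rho$, the pair is an actuator with command bound $m_1a\rho^2/4$.*

*Proof.* Normalize $m_1+m_2=1$ and $|w|=1$, where $w=\zeta_1-\zeta_2$. Let $\sigma$ be the size of the commanded parts and $P=Q_1/m_1+Q_2/m_2$. By (2),
$$\dot w=i(1/\bar w+\bar P/\bar w^3)+O(\sigma^3+\eta).$$
Therefore
$$\frac d{dt}\big(w^n|w|^2\big)=inw^n+\frac{iw^n}{|w|^4}\big((n+1)\bar Pw^2-P\bar w^2\big)+O(\sigma^3+\eta).\tag{7}$$
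By (1), $|w|=1+O(\sigma^2+\eta T)$ during a round. We apply Lemma 2 on successive periods of the free rotation.

(a) Take $\chi_2=0$ and $\chi_1=\alpha_1+\alpha_2\bar w$, with $|\alpha_1|,|\alpha_2|\le\lambda$. Averaging (7) gives $\langle w^2\rangle=\sigma^2\alpha_1/2$ and $\langle w^3\rangle=\sigma^2\alpha_2/3$. The errors are $O(\sigma^2\lambda^2+\sigma^{5/2}+T^{-1}+\eta T)$. The moments of the binary are
$$Q=m_1m_2w^2+Q_1+Q_2,$$
$$M=m_1m_2(m_2-m_1)w^3+3w(m_2Q_1-m_1Q_2)+O(\sigma^3).$$
With the same errors,
$$\langle Q\rangle=m_1\Big(1+\frac{m_2}2\Big)\sigma^2\alpha_1,\qquad \langle M\rangle=m_1m_2\Big(3+\frac{m_2-m_1}3\Big)\sigma^2\alpha_2 .$$
Choose $\lambda$ small, then $\sigma$ small. Put $\kappa=c\lambda\sigma^2$, and finally choose $T$ and $\eta$.

(b) Take $\chi_1=w^2\operatorname{Re}(\alpha_1\bar w^2)$ with $|\alpha_1|\le a$. This is a real multiple of $\bar S_1$. Now (7) gives $\langle w^2\rangle=-\rho^2\alpha_1/2$. Hence
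$$\langle Q\rangle=m_1^2\rho^2\alpha_1/2+O(\rho^{5/2}+T^{-1}+\eta T),$$
while $I\approx m_1m_2$. Choose $T$ large. Then choose $\eta$ small, in particular so small that the parked actuator can follow changes of the total size. ∎

For binaries, Lemma 1(a) holds for $q$ and $q'$ simultaneously, with the same proof.

### 3.5 A resonance

On a closed level curve of $h$, the three vortices return after one period rotated by an angle $\beta(h)$.

**Lemma 4.** *For masses $(1,\gamma,\gamma)$ with $\gamma$ small, there is a closed level curve $h=h_*$ meeting $\mathcal C$ on which*

- *$\beta=\pi$ and $\beta'\ne0$;*
- *$\langle\mathcal Q\rangle\ne0$;*
- *no $S_j$ vanishes;*
- *$|S_j|$ is not constant for at least one of the two light vortices.*

*Proof.* Let $z_1,z_2$ be the positions of the light vortices relative to the heavy one. Then
$$\dot{\bar z}_j=-i\Big(\frac{1+\gamma}{z_j}+\gamma g_j\Big),\qquad g_1=\frac1{z_2}+\frac1{z_1-z_2},\qquad g_2=\frac1{z_1}+\frac1{z_2-z_1}.$$
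For $\gamma=0$ the orbits are circles, and $\beta=2\pi/(|z_2/z_1|^2-1)$. Up to a constant, $h/\gamma$ tends to $\log(|z_1/z_2|+|z_2/z_1|)$. The implicit function theorem gives an orbit with $\beta=\pi$ and $\beta'\neq0$ near
$$z_1=e^{it},\qquad z_2=\sqrt3\,e^{it/3}.$$
No $S_j$ vanishes on it.

We have
$$\frac d{dt}(z_j^2|z_j|^2)=2i(1+\gamma)z_j^2+i\gamma\,(3z_j^2\bar z_j\bar g_j-z_j^3g_j).$$
Expand $g_j$ in powers of $z_1/z_2$. On the limiting orbit, the last bracket has mean $-1/\sqrt3$ for $j=1$ and $3\sqrt3-3\sqrt3=0$ for $j=2$. Since $\mathcal Q=\gamma(z_1^2+z_2^2)-\gamma^2(z_1+z_2)^2/(1+2\gamma)$, it follows that
$$\langle\mathcal Q\rangle=\frac{\gamma^2}{2\sqrt3}+O(\gamma^3).$$

At a collinear instant put $x=|z_1|^2$, $y=|z_2|^2$ and $v=|z_1-z_2|^2$. Then $|S_1|=1/x+\gamma/v$ and $|S_2|=1/y+\gamma/v$, and $\mathcal I$ is proportional to $x+y+\gamma v$. Suppose these three quantities agree at conjunction and at opposition, and mark the latter by primes. As $v\ne v'$, elimination gives $xx'+yy'=vv'$. For $\gamma\to0$ this reads $10=4$, which is false. ∎

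Fix $\nu\ge3$ so large that Lemma 4 holds for $\gamma=1/(2^\nu-2)$.

### 3.6 Motors

A *core* is an actuator from Lemma 3(b) with $m_1=\gamma$.

**Proposition 5.** *The constants $R,a,\Lambda,\kappa,T_0,\rho$ can be chosen so that two motors and a core, with masses in the ratio $1:1:1/\gamma$, form a motor with the same constants.*

*Proof.* We work in own units. The triple is ready when

- its three parts are ready;
- its shape is near the curve of Lemma 4, with $|h-h_*|\le\rho$;
- the two motors have size $\rho r$, within the tolerance of Lemma 2;
- the core has size $\epsilon_cr$, within a factor 2.

Here $\epsilon_c\le\rho^2$ is as small as Lemma 1 requires for the core. Choose $R$ and $\Lambda$ large in terms of the orbit and $\gamma$, so that Lemmas 1 and 3(b) apply.

*Reduction to a pendulum.* Let $\mathcal A(\zeta)$ be the mean of $\mathcal Q/\mathcal I$ over one period of the free motion from $\zeta$. Its modulus is a constant $a_0\in(0,1]$ on $h=h_*$. Put $a=a_0/2$, $\phi=\arg\mathcal A$ and $y=(h-h_*)/\rho$.

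We use one period as a window. In the free motion, $\mathcal A$ and $\mathcal Q$ are multiplied by $e^{2i\beta(h)}=1+O(\rho y)$ over a window. So Lemma 2 gives, with $\hat s=s/\rho^2$,
$$\Delta\phi=\rho\,b_1y+O(\rho^2),\qquad \Delta y=\rho\big(b_2\operatorname{Im}(\hat se^{i\phi})+\upsilon\big)+O(\rho^{3/2}).$$
Here $b_1=2\beta'(h_*)\neq0$, and $b_2>0$ is a constant. By (6) and the last claim of Lemma 4, $\upsilon$ can be chosen freely in an interval $[-\upsilon_0,\upsilon_0]$. The number $\upsilon_0>0$ depends only on $a$ and the orbit.

A round contains about $T_0/\rho$ windows, up to a constant factor. As $\rho\to0$ with $T_0$ fixed, the scheme therefore converges uniformly to
$$\phi'=b_1y,\qquad y'=b_2\operatorname{Im}(\hat se^{i\phi})+\upsilon,\qquad|\upsilon|\le\upsilon_0 .$$
The mean of $q$ converges to the mean of $a_0e^{i\phi}$.

*Control of the pendulum.* Choose $\phi_1>0$ with $\sin\phi_1\le\frac14$ and $b_2\Lambda\sin\phi_1\le\upsilon_0/2$. Put $\kappa=a_0\sin\phi_1$. The four states
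$$y=0,\qquad e^{i\phi}=\pm e^{\pm i\phi_1}\bar s/|s|$$
are equilibria for constant controls with $|\upsilon|\le\upsilon_0/2$. (For $s=0$, use any unit number in place of $\bar s/|s|$.) The convex hull of the four values $a_0e^{i\phi}$ contains every allowed command.

An analytic control-affine system on a connected manifold is controllable if its drift is recurrent, the Lie rank condition holds, and the controls fill a neighbourhood of 0 [13, Ch. 4]. This applies to the pendulum on the cylinder. Near each of the four equilibria, the remaining control gives uniform local controllability. By compactness, each equilibrium can be reached in a time $T_1$ that is uniform over $|y|\le1$ and $|\hat s|\le\Lambda$.

We visit the four equilibria in turn and rest at each for the appropriate fraction of the round. For $T_0$ large and then $\rho$ small, we get $|\langle q\rangle-\chi|\le\kappa/10$, and $|y|\le1$ at the end.

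*The core.* By (1), $|\Delta\log I|\le3\Lambda\kappa\rho^2\tau$ over a round, because the part of $\langle q\rangle$ parallel to $\bar s$ does not contribute. By Lemmas 1(b) and 3(b), the logarithm of the core's own $I$ can be changed at rate $c_0\gamma a\rho^2/4$. Here $c_0$ depends only on the orbit. Decrease $\phi_1$, before choosing $T_0$, so that $24\Lambda\kappa\le c_0\gamma a$. Then the core keeps up, and the triple ends ready. ∎

## 4 Reassembly

Let $X_0$ be a seed. Given a motor $X_n$, define the binaries *of depth $n$* by
$$B_0=X_n,\qquad B_{j+1}=(B_j,B_j).$$
Define further binaries by $P_{\nu-1}=B_{\nu-1}$ and $P_j=(B_j,P_{j+1})$.

The pair $(X_n,(X_n,P_2))$, operated as in Lemma 3(b), is a core with $2^\nu-2$ times the mass of $X_n$. Together with two more copies of $X_n$ it forms the motor $X_{n+1}$.

Only finitely many types of actuator occur, and their constants are independent of $n$. Each ratio $\epsilon$ in Lemma 3 is chosen small in terms of the constants of the two parts.

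### 4.1 Steering the shape

**Lemma 6.** *Take three actuators of common size $\sigma$, in an external field with $|F'|\le\sigma^3$. Fix two regular level curves of $h$ that meet $\mathcal C$. For small $\sigma$, the shape can be steered from a neighbourhood of the first to within $O(\sigma^2)$ of the second, in a time bounded in terms of $\sigma$.*

*Proof.* Call a shape *good* if some $|S_j|$ is non-constant along its orbit. This is an open condition. By analyticity, the first term in (6) can then be given either sign on every window. Each $S_j$ vanishes only at two shapes, which are not equilibria, so Lemma 2 applies.

On $\mathcal C$ we have
$$m_1|S_1|+m_2|S_2|-m_3|S_3|=2m_1m_2|\zeta_1-\zeta_2|^{-2},$$
and cyclically. So the $|S_j|$ determine the distances smoothly.

An orbit through a non-equilibrium point of $\mathcal C$ either meets $\mathcal C$ at a second point or tends to a saddle. In both cases it is good. The separatrices of a saddle are good too. They are exchanged by the reflection, so they leave with a nonzero component along $\mathcal C$, while $|S_j|$ is even under the reflection.

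The two level curves are therefore linked by a finite chain of arcs of good points transversal to the flow, in which consecutive arcs meet a common closed orbit. To build it, follow $\mathcal C$ and bypass each saddle on two short arcs across its separatrices. Small orbits around a collision link the two adjacent arcs of $\mathcal C$.

Whenever the shape crosses the current arc, we use (6) to change $h$ by any amount up to $c\sigma^2$. We choose the steps so that $h$ lands at least $c\sigma^2/4$ away from every critical value. On such a level the free speed is at least $c'\sigma$, whereas the perturbation is $O(\sigma^2)$. So the shape returns to the arc in time $O(\log(1/\sigma))$. Meanwhile we command $\chi_j=0$, and $h$ drifts by only $O(\sigma^{5/2}\log(1/\sigma))$. In this way we traverse each arc. ∎

### 4.2 Building the next motor

**Proposition 7.** *In a sufficiently weak ambient field, a ready $B_{\nu+1}$ of depth $n$ can be turned into a ready $B_1$ of depth $n+1$. In own units, the duration and the radius are bounded and the size changes by at most 1%. All bounds are independent of $n$.*

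*Proof.* Each step below takes a bounded time, so the ambient field is negligible once it is weak enough.

*Opening and closing.* Regard a nested binary $((1,2),3)$ as three actuators. Let $d_j$ be the distance from $\zeta_j$ to the nearest other center, so that $r_j=\epsilon_jd_j$ with $\epsilon_j$ small. In units of $d_j$, the ambient $f'$ of actuator $j$ is bounded above and below. So by Lemma 1(b) we can move $\log I_j$ at slope $c\kappa_j/d_j^2$ down to a tiny common size $\sigma$, and hold it there.

By (2), $|\dot H|\le C\sum I_j/d_j^4$. Also $\mathcal I+\sum I_j$ is conserved. Hence $h$ changes by
$$O\Big(\sum\epsilon_j^2/\kappa_j\Big)+o(1)\qquad(\sigma\to0).$$
This is small, so the shape stays on nearly the same level curve.

The same estimate covers the reverse process, timed so that all three actuators reach their final sizes together. It produces a nested binary from a small orbit around a collision; the inner binary is then adjusted in size by Lemma 1(b). From the curve $h=h_*$ it produces a ready motor. There the change of $h$ is $O(\rho^2)$, provided $\epsilon_c$ is small enough.

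Combined with Lemma 6, this turns $((1,2),3)$ into $(1,(2,3))$. If the three parts are suitable, it turns $((1,2),3)$ into a motor.

*Changing one part of a binary.* Shrink that part by Lemma 1(b) until its ambient field is weak enough in its own units. Change it, and then resize both parts as the new binary requires. By (1), their distance hardly changes.

*The sequence of moves.* We have $B_\nu=(B_{\nu-1},P_{\nu-1})$. The moves
$$((B_j,B_j),P_{j+1})\to(B_j,P_j),\qquad j=\nu-2,\dots,1,$$
lead to $(B_1,P_1)$. Change the part $P_1=((X_n,X_n),P_2)$ into the core. Then turn $((X_n,X_n),\text{core})$ into $X_{n+1}$. Finally, apply all this to each half of $B_{\nu+1}$. ∎

## 5 Linearization about a row

### 5.1 The reference motion

We consider flat rows made of *cells* $J\in\mathbb Z$. In a *single row*, each cell holds one vortex of mass 2 at $\pi J$. In a *double row*, it holds two vortices of mass 1 at $\pi J\pm w/2$.

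Let $S$ and $S'$ be the values of $f'$ and $f''$ at a vortex. For the single row, $S=-\frac23$ and $S'=0$. For the double row, $S=\cot'w-\frac13$ and $S'=\pm\cot''w$. We only use $|\sin w|\le1$, where $S\neq0$.

We command moments of the form
$$Q=x\bar S-\frac{S'M}{2S},\qquad x\in\mathbb R,\quad M\in\mathbb C.\tag{8}$$
The leading term in (1) then vanishes. For $x_\pm=x$ and $M_\pm=\pm M$, (2) without its remainder gives
$$\dot{\bar w}=-i\big(2\cot w+2x\bar S\cot''w+D(w)M\big),\qquad D=\tfrac23\cot'''w-\frac{(\cot''w)^2}S .\tag{9}$$
The point $w=\pi/2$ is a saddle of the free motion, and $D(\pi/2)=-\frac43$.

Fix $d>0$ small and let $\sigma\ll d$. We define a reference solution $w^*$ of (9) with $w^*(0)=\pi/2$.

On $[0,1]$, a suitable constant $M=O(c\sigma^3)$ moves $w^*$ to $\pi/2-c\sigma^3+O(\sigma^6)$. This point lies inside the loop $|\sin w|<1$ around 0.

Afterwards take $M=0$ and $x=c\sigma^2\frac d{dt}|S|^2$, the derivative being taken along the free flow. As in (6), $-\log|\sin w|$ then increases. Each turn takes time $O(\log(1/\sigma))$. It gains at least $c_d\sigma^2$, because $|S|=|\sin^{-2}w+\frac13|$ is non-constant on every level curve. So $|\sin w^*|\approx d$ at an integer time less than $\sigma^{-3}$.

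### 5.2 Feedback

Let $\xi=\xi_1+i\xi_2$ be the displacement of the center of a cell. In the double row, let $b$ be the perturbation of $w$. We linearize (2) along a unit segment of the free motion with $d/2\le|\sin w|\le1$, or about the single row. The controls $(x,M)$ in (8) may now depend on the vortex.

Take the Fourier transform in $J$, with variable $k\in[-\pi,\pi]$. The symbols come from derivatives of
$$\sum_l\frac{e^{ikl}}{w+\pi l}=\frac{e^{i(\pi-k)w/\pi}}{\sin w}\qquad(0<k<2\pi).$$
They are Lipschitz on the circle and smooth on each side of $k=0$. Put
$$\lambda(k)=2\sum_{l\ne0}\frac{1-\cos kl}{(\pi l)^2}=\frac{2|k|}\pi+O(k^2).$$
Without control,
$$\dot\xi=-\lambda\,(\xi_2,\xi_1)+O(k^2)\xi+O(k)b,\qquad\dot b=O(k)\xi+O(1)b .$$
The $O(k)$ terms vanish at $k=0$ by antisymmetry of the forces and by translation invariance. The first term is the Kelvin–Helmholtz instability.

Let $G=\begin{pmatrix}0&-1\\1&-2\end{pmatrix}$, so that $(G+1)^2=0$.

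**Lemma 8.** *There is a linear translation-invariant feedback that gives Lipschitz controls on the unit window in terms of $(\xi,b)$ at its start, with the following properties.*

*The resulting map over the window has a Lipschitz symbol*
$$A(k)(\xi,b)=\big(P(k)\xi+O(k)b,\ 0\big),\qquad P=1+\lambda G+O(k^2),\qquad|P|\le1-c|k|,$$
*in a fixed norm. The symbol of the feedback is Lipschitz, except for one term that applies $\mathcal H(k)=\operatorname{sgn}(k)\psi(k)$ to $\xi$. Here $\psi$ is a smooth even cutoff near 0. The constants depend only on $d$, and are absolute for the single row.*

*Proof. Nonzero $k$.* With $x=0$, the forcing is a complex matrix $\mathcal B(w,k)$ applied to $M$.

Where $S'=0$, that is, for the single row and at $w=\pi/2$, $\mathcal B$ is a multiple of the graph Laplacian with weights $|\zeta_j-\zeta_l|^{-4}$. It is invertible for $k\neq0$. Since $\det\mathcal B$ is meromorphic in $w$ and nonzero at $\pi/2$, its zeros are isolated.

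Hence on every segment there are times at which both $\mathcal B(w,k)$ and $\mathcal B(w,-k)$ are invertible. For $|k|\ge k_0>0$ we can therefore steer the state to zero, using the controllability Gramian.

*Small $k$.* By (9), $b$ is controllable at $k=0$, since the zeros of $D$ are isolated and exclude $\pi/2$. By continuity it is controllable for small $k$. These controls change $\xi$ only at order $k$.

Now choose $x(t)\ge0$, not identically zero, supported where $D\neq0$. Choose $M$ to cancel its effect in (9). Let $F_{jl}$ be the resulting forces in the periodic row, so that $\sum_lF_{jl}=0$.

Modulate this control by $e^{ikJ}$. By antisymmetry, the total force on a cell is
$$-\frac{ik}{2}\sum(J_j-J_l)F_{jl}+O(k^2),$$
where $j$ runs over one cell and $l$ over the row. Since $\sum_lF_{jl}=0$, we may replace $\pi(J_j-J_l)$ by $\zeta_j-\zeta_l$. Using $zK''=-2K'$ and $zK'''=-3K''$, we find
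$$\frac12\sum(\zeta_j-\zeta_l)F_{jl}=\frac i2\sum_j(2S Q_j+S'_jM_j)=i\sum_jx|S|^2 .$$
So this control changes $\xi_2$ by a nonzero multiple of $ik$. It changes $\xi_1$ only by $O(k^2)$ and $b$ by $O(k)$.

Apply it with an amplitude proportional to $\operatorname{sgn}(k)(\xi_1-\xi_2)$, and use the $b$-control to steer $b$ to zero. This adds $2\lambda(\xi_1-\xi_2)$ to $\xi_2$ and gives $P=1+\lambda G+O(k^2)$. Choose a Euclidean norm in which $G$ is strictly dissipative.

Finally, interpolate between the two feedbacks with $\psi$. Uniformity follows from compactness of the family of segments. ∎

### 5.3 Estimates in the supremum norm

We replace $\mathcal H$ by $\mathcal H_*=\mathcal H\min(1,\sigma^{-20}|k|)$, which has a summable kernel.

A *flux term of size $\delta$* is a sum or integral, of bounded total weight, of terms $EN$. Here $\|N\|_\infty\le\delta$, and $E$ is a multiplier with Lipschitz symbol whose $\xi$-row is $O(k)$.

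Now let the vortices be binaries of size comparable to $r$, following the reference commands plus the feedback. Let $e_n=(\xi,b)$ be the deviation from the reference at time $n$. As long as deviations and feedback commands are $o(r^3)$,
$$e_{n+1}=A_ne_n+(\text{flux term of size }Cr^4)+O(\sigma^{20}\|e_n\|_\infty).\tag{10}$$

To see this, consider the three sources of error.

- The terms dropped in linearizing (2) are antisymmetric and $O(r^4|J_j-J_l|^{-3})$. Their sum over a cell is $N_J-N_{J-1}$, where $N_J=O(r^4)$ is the force across the boundary of the cell.
- By Lemma 1(a), the tracking errors of $Q$ and $M$ have time integrals $O(r^4)$. They act through antisymmetric forces and become flux terms after an integration by parts.
- The last term in (10) comes from $\mathcal H-\mathcal H_*$, by the inequality below.

By (1) and (8), $I$ changes by $O(r^4)$ per window. Adding $\pm iCr^4\bar S$ to $Q$ makes it rise or fall by at least $r^4$, as we choose. This costs one more flux term, and we use it to regulate sizes.

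Carlson's inequality bounds the $\ell^\infty$ operator norm of a multiplier with symbol $\mu$ by
$$C\big(\|\mu\|_{L^2}+\|\mu\|_{L^2}^{1/2}\|\mu'\|_{L^2}^{1/2}\big).$$
Let $U$ be a product of $n\geq1$ maps $A$. Then
$$|U|\le Ce^{-cn|k|},\qquad |U'|\le Cne^{-cn|k|},$$
$$|UE|\le C|k|e^{-cn|k|},\qquad |(UE)'|\le C(1+n|k|)e^{-cn|k|}.$$
Hence
$$\|U\|\le C,\qquad\|UE\|+\|\mathcal H_*UE\|\le\frac C{1+n},\qquad\|\mathcal H_*\|\le C\log\frac1\sigma .\tag{11}$$
The case $n=0$ is direct.

For the single row we need one sharper bound. Carlson's inequality gives $\|P^n-e^{n\lambda G}\|\le C/n$. Moreover
$$e^{n\lambda G}=e^{-n\lambda}\big(1+n\lambda(G+1)\big).$$
Here $e^{-n\lambda}$ is convolution with a probability measure, and $n\lambda e^{-n\lambda}$ is a bounded operator uniformly in $n$. Use the norm
$$|\xi|_*=\max(C_1|\xi_1-\xi_2|,|\xi_1+\xi_2|)$$
with $C_1$ large. Since $(G+1)\xi=(\xi_1-\xi_2)(1,1)$, we obtain
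$$\|P^n\|_*\le\tfrac32\qquad\text{for large }n.\tag{12}$$

## 6 The cascade

### 6.1 One merger in the flat row

**Proposition 9.** *There are $\sigma,\Theta>0$ with the following property. Consider a row of ready binaries $B_j$, $1\le j\le\nu$, of mass 1. Let their sizes be within a factor 4 of $\sigma$, and let their centers be within $\sigma^{7/2}$ of the points $\pi J\pm\pi/4$, in the norm $|\cdot|_*$.*

*In time $\Theta$, each pair can be turned into a ready $B_{j+1}$, or, for $j=\nu$, into a ready $B_1$ of the next depth. Its size is within a factor 2 of $2\sigma$, and its center is within $1.6\,\sigma^{7/2}$ of $\pi J$.*

*Proof.* We choose $d$ small in terms of the actuators, and then $\sigma$. Constants $C$ are independent of both, while $C_d$ may depend on $d$. The whole process will last $O(\sigma^{-10})$, so the last term of (10) is negligible throughout.

*Approach.* Follow $w^*$ with the feedback of the double row. By (10) and (11),
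$$\|e_n\|_\infty\le C_d\Big(\sigma^{7/2}+\sigma^4\log\frac1\sigma\Big).$$
The feedback commands are at most $C_d\sigma^{7/2}\log(1/\sigma)=o(\sigma^3)$, so the actuators can obey them. The $\xi$-row of $A_n-1$ is $O(k)$, and there are fewer than $\sigma^{-3}$ windows. Hence the total change of $\xi$ is a flux term of size at most 1.

*Closing the pairs.* Now $|w^*|\approx d$. Switch off the feedback and let $w^*$ move freely. By Lemma 1(b), let the parts of each pair grow to the size required in their binary, with $r(t)^2$ increasing at a rate $\vartheta\approx c\kappa/d^2$. Here $\kappa$ belongs to the parts, and the final size is $\epsilon$ times that of the pair. We choose $\vartheta$ so that the duration is an integer.

Write $\log(w/w^*)=\delta_1+i\delta_2$ in each cell. We have $\frac d{dt}\log w=2i/|w|^2$, plus the effect of the other cells and of the moments of the parts. So (2) gives, in supremum norms,
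$$|\dot\delta_1|\le C\big(|\delta_1|+|\delta_2|+|\xi|+r^2/d^4\big),$$
$$|\dot\delta_2|\le C|\delta_1|/d^2+C\big(|\delta_1|+|\delta_2|+|\xi|+r^2/d^4\big),$$
$$|\dot\xi|\le C\big(|\xi|+d^2|\delta_1|+d^2|\delta_2|+r^2\big).$$
Put $Y=\|\delta_1\|_\infty+c'\kappa\|\delta_2\|_\infty+\|\xi\|_\infty$. For $c'$ small and then $d$ small,
$$\dot Y\le\vartheta Y/10+Cr^2/d^4 .$$
Therefore $Y\le Cr^2/d^2+C_d\sigma^{3.3}$. The constant in the first term depends on $\kappa$ but not on $\epsilon$. Since $\epsilon$ is small in terms of $\kappa$, both $\delta_1$ and $\delta_2$ stay small.

The right side of the $\xi$-equation consists of flux terms, and its time integral is $O(d^4)$. So each pair becomes a ready binary of size comparable to $d$, and $\xi$ changes by a flux term of size $Cd^4$.

*Shrinking.* Restart the clock and use the feedback of the single row. Keep the sizes comparable to
$$r_n=\max\big((n+d^{-4})^{-1/4},\,2\sigma\big).$$
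This is possible because $r_n^2$ decreases by only $O(r_n^6)$ per window. By (10) and (11), the deviations and the feedback commands are at most
$$C_d\,\sigma^{7/2}\log\frac1\sigma+\frac{Cd^4}{1+n}+C\sum_{i\le n}\frac{r_i^4}{1+n-i}\le C_d\,\sigma^{7/2}\log\frac1\sigma+Cr_n^4\log\frac1{r_n}.$$
This is much smaller than $r_n^3$, so the actuators can obey the commands.

Continue until the total time is $\Theta=\lceil\sigma^{-10}\rceil$. For $j=\nu$, apply Proposition 7 during one of the last windows. This takes time $O(\sigma^2)$, so it adds only another flux term of size $C\sigma^4$.

By (11), all flux terms together contribute $O(\sigma^4\log(1/\sigma))$ to the final $\xi$. By (12), the initial deviation contributes at most $\frac32\sigma^{7/2}$. ∎

After halving lengths and masses, the conclusion of Proposition 9 is again its hypothesis, with $0.8\,\sigma^{7/2}$ in place of $\sigma^{7/2}$. From now on $\sigma$ and $\Theta$ are fixed.

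### 6.2 The curved sheet

By rescaling time we may assume that the sheet has mass 1. Define the smooth function $v$ and the moving curve $z$ by
$$\overline{v(s)}=-i\,{\rm p.v.}\!\int\frac{ds'}{z_0(s)-z_0(s')},\qquad z(s,t)=z_0(s)+tv(s).$$

Fix $\theta\in[0,1)$. For $L=2^{-n}$, *generation $n$* has one actuator of mass $L$ for each interval $\theta+[jL,(j+1)L)$. Its *home* is $z(s,t)$, where $s$ is the midpoint of the interval.

Two members of generation $n$ that make up an interval of generation $n-1$ form a cell. We measure the cell with midpoint $s$ in *local units*:

- origin $z(s,t)$;
- complex length unit $\ell=\frac2\pi Lz_0'(s)$;
- mass unit $L$;
- time unit $|\ell|^2/L$.

Let $N$ be large. At $t=0$, place generation $N$ at its homes, as ready binaries $B_1$ of depth 0 and local size $\sigma$. Put
$$t_n(s)=(2^{-n}-2^{-N})\,\tau(s),\qquad\tau(s)=\frac4{\pi^2}\Theta|z_0'(s)|^2 .$$
Each cell carries out the procedure of Proposition 9 on $[t_n(s),t_{n-1}(s)]$, which has local length $\Theta$.

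In its feedback, a cell uses only the cells within $\Lambda_L$ places of it, where $\Lambda_L\to\infty$ slowly as $L\to0$. The last window of each actuator is adjusted by $O(L)$ local units, so that both members of the next cell are ready when it starts.

**Proposition 10.** *There is $n_0$, independent of $N$ and $\theta$, such that this process can be carried out down to generation $n_0$. Each generation satisfies the hypothesis of Proposition 9 in local units.*

*Proof.* Suppose that, up to some time, all cells obey the bounds in the proof of Proposition 9 with doubled constants. Consider a cell of generation $n$ with midpoint $s$.

Then $t=O(L)$. Since $\tau$ is bounded above and below, the current generation differs from $n$ by a bounded amount everywhere on the curve. So all vorticity with label $s'$ lies within $O(L)$ of $z(s',t)$.

It follows that the cells more than $\Lambda_L$ places away induce the velocity $v(s)+O(1/\Lambda_L)+o(1)$ at our cell. In local units, the derivatives of their field are $O(1/\Lambda_L)$. The distant part of a flat row likewise induces a field of size $O(1/\Lambda_L)$. By (3), the time regularity needed in Lemma 1 also holds.

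For the cells within $\Lambda_L$ places, the homes, units and clocks agree with those of a flat row up to $O(\Lambda_L^2L)$, which tends to zero.

Thus in local units all equations of Section 6.1 hold up to errors $o(1)$ as $L\to0$, uniformly in $s,\theta,N$. A merger has a fixed number of windows, and all operators involved have summable kernels. So the deviations of our cell differ by $o(1)$ from the values given by the flat recursion, applied to the data and error terms of the nearby cells.

For $n\ge n_0$, the doubled bounds therefore hold with strict inequality and cannot be violated a first time. At the end of the merger, the deviation in the new local units is at most $0.8\,\sigma^{7/2}+o(1)\le\sigma^{7/2}$. ∎

## 7 Euler solution

### 7.1 The limit

Let $T_*=2^{-n_0-1}\min\tau$. For $t\le T_*$, let $\mu^N(t)=\sum m_p\delta_{z_p}$ be the mass distribution of the $N$-th construction.

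Every seed has mass $2^{-N-1}$. By (3),
$$\frac d{dt}\int\varphi\,d\mu^N=\iint_{z\ne z'}W_\varphi\,d\mu^Nd\mu^N+O\big(2^{-N}\|\nabla^2\varphi\|_\infty\big).\tag{13}$$
The $\mu^N$ are thus weakly equicontinuous in time. A subsequence converges weakly, uniformly in $t$, to probability measures $\mu(t)$. These satisfy $2\pi\mu(0)=\omega_0$, and their support lies within $Ct$ of the initial curve.

Next we bound the concentration. At time $t$ the current generations have $L$ comparable to $t+2^{-N}$. A disc of radius $r\ge L$ contains mass $O(r)$.

Below that scale, each cluster other than a seed consists of two or three parts. Each part has at most a fixed fraction, less than 1, of the mass. The sizes and mutual distances of the parts are at least a fixed fraction of the size of the cluster. These fractions are independent of the depth, because only finitely many types and procedures occur. Hence there is $\alpha>0$ such that every disc $D_r$ of radius $r$ satisfies
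$$\mu^N(t)(D_r)\le C(r^\alpha+2^{-N}),\qquad\mu(t)(D_r)\le Cr^\alpha .\tag{14}$$

The kernel $W_\varphi$ is bounded, and continuous off the diagonal. By (14), the diagonal does not contribute in the limit. So (13) holds for $\mu$ with no error term.

Let $u$ be the Biot–Savart velocity of $\omega=2\pi\mu$. By (14) and Hölder's inequality, $u(t)$ is bounded in $L^p_{\rm loc}$ for some $p>2$. Weak continuity of $\mu$ gives continuity of $u$ in $L^1_{\rm loc}$. Therefore $u\in C([0,T_*];L^2_{\rm loc})$.

For such velocities the symmetrized vorticity equation is equivalent to the weak form of the Euler equations [7, 19]. Delort's theorem, applied at time $T_*$, extends $u$ to all times.

### 7.2 The solutions are distinct

We have obtained a solution for each $\theta$. Suppose $\theta-\theta'$ is not a dyadic rational. Then
$$\operatorname{dist}\big(2^n(\theta-\theta'),\mathbb Z\big)\ge\tfrac14$$
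for infinitely many $n$.

Fix a label $s_0$. For a large such $n$, consider the time $t=2^{-n}\tau(s_0)$. Within a fixed number of places of $s_0$, this time is within $o(1)$ local units of the start of generation $n$. So near $z(s_0,t)$ the measure $\mu(t)$ consists of pieces of mass $L$, each within $C\sigma L$ of its home.

The homes for $\theta$ and for $\theta'$ are at least $cL$ apart. Since $\sigma$ may be taken as small as we like, the two vorticities differ at time $t$. These times tend to zero. There is a continuum of classes of $\theta$ modulo the dyadic rationals, and the Theorem follows. ∎
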